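\documentclass[12pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\let\eps\varepsilon
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{keyagain}{Lemma \ref{key}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Partitioning Point Sets in O-minimal Structures and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finite set of points in $\RR^d$ can be split into $t$ parts of nearly equal size, so that each member of a given family, definable in an o-minimal structure, crosses only $O(t^{1-1/d+\eps})$ parts. We also prove a cutting lemma with $O(r^{d+\eps})$ cells for such families. Both exponents are optimal up to $\eps$. They were previously known for $d\le 2$, while in higher dimensions the known bounds had $2d-2$ in place of $d$. Polynomial partitioning is not available in this setting. Instead, our strategy resembles the one that Sharir and Zahl used to cut curves into pseudo-segments: we express the obstruction through depth cycles of length two, and we remove these cycles recursively. The Erd\H{o}s--Szekeres theorem shows that only linearly many pairs need attention at each step.

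As a consequence, the bound of Fox, Pach, Sheffer, Suk and Zahl for Zarankiewicz's problem holds in every o-minimal structure and in all dimensions. We also obtain incidence bounds for sparse polynomials that do not depend on the degree, and an o-minimal regularity lemma with $O(\delta^{-d-\eps})$ parts.
\end{abstract}

\section{Introduction}

Let $M$ be a dense linear order without endpoints, such as $\RR$. A \emph{structure} on $M$ designates certain subsets of the spaces $M^d$ as \emph{definable}. These include the singletons and the order relation, and any set described by a first-order formula in terms of definable sets is again definable. The structure is \emph{o-minimal} if every definable subset of $M$ is a finite union of points and intervals. The semi-algebraic sets form such a structure, and it stays o-minimal when the exponential function is added~\cite{Wil}. See~\cite{vdD} for an introduction. We fix an o-minimal structure for the rest of the paper.

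A \emph{definable family} in $M^d$ consists of the fibers $E_a=\{x\mid (x,a)\in E\}$, $a\in M^s$, of a definable set $E\subset M^d\times M^s$. Such families play the role of sets of constant description complexity. We say that a set $F$ \emph{crosses} a set $X$ if $F$ contains some, but not all, of the points of $X$.

Many arguments in combinatorial geometry begin by dividing space, or a point set, into pieces that are rarely crossed. For halfspaces, optimal divisions are given by the cutting lemma of Chazelle and Friedman~\cite{CF} and the partition theorem of Matou\v{s}ek~\cite{Mat}. For semi-algebraic sets one can use the polynomial partitioning theorem of Guth and Katz~\cite{GK} and its multilevel versions~\cite{MP,TY}.

Basu~\cite{Basu} began the study of arrangements of definable sets. A basic obstacle in this area is that polynomial partitioning does not carry over. There is no B\'ezout-type bound: the topology of the zero set of a polynomial on a definable hypersurface can grow arbitrarily fast with the degree~\cite{BLN}. For semi-Pfaffian sets there is a weaker substitute, whose exponents depend on the Pfaffian chain~\cite{LNV}. In the plane the obstacle was bypassed by Basu and Raz~\cite{BR}, who proved an o-minimal Szemer\'edi--Trotter theorem, and by Chernikov, Galvin and Starchenko~\cite{CGS}, who proved an optimal cutting lemma. For $d\geq3$, the best general result that we know of is due to Anderson~\cite{And}. It extends the vertical decomposition of~\cite{CEGS} and, together with~\cite{CGS}, gives cuttings with $O(r^{2d-2})$ cells in o-minimal expansions of groups. Whether the semi-algebraic partition and incidence bounds hold for definable sets has remained open.

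We answer this question affirmatively, up to an $\eps$ in the exponent.\footnote{Throughout, implicit constants may depend on $\eps$ and on the definable families involved. They never depend on the finite sets of points and parameters.}

\begin{theorem}[Partitioning a point set]\label{partition}
For every definable family $\{E_a\}$ in $M^d$, $d\ge1$, there is a definable family $\D$ with the following property. Let $\eps>0$, let $P\subset M^d$ be a set of $m$ points, let $1\le k\le m$ be an integer, and put $t=\lfloor m/k\rfloor$. Then there are a partition $P=P_1\cup\dots\cup P_t$ with $k\le |P_i|<2k$, and sets $\Delta_i\in\D$ with $P_i\subset\Delta_i$, so that every set $E_a$ crosses $\Delta_i$ for $O(t^{1-1/d+\eps})$ indices $i$.
\end{theorem}

The companion statement divides the whole space with respect to finitely many sets.

\begin{theorem}[Cutting lemma]\label{cutting}
For every definable family $\{E_a\}$ in $M^d$ there is a definable family $\D$ with the following property. Let $\eps>0$, let $A$ be a set of $n$ parameters, and let $r\ge2$. Then $M^d$ can be partitioned into $O(r^{d+\eps})$ members of $\D$, each of which is crossed by $E_a$ for at most $n/r$ parameters $a\in A$.
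\end{theorem}

\begin{remark}
The families $\D$ do not depend on $\eps$. The exponents $1-1/d$ and $d$ cannot be lowered, even for halfspaces in $\RR^d$; see~\cite{Mat}.
\end{remark}

Our strategy resembles that of Sharir and Zahl~\cite{SZ}. Building on~\cite{ESZ,ArS}, they express each lens of a planar arrangement as a \emph{depth cycle of length two}, that is, a pair of objects each of which passes above the other. They then remove these cycles by recursing on the cells of a polynomial partition. In their work the height of a curve is its slope. Here the heights are those of the possible ceilings of a prism, and it is depth cycles among the ceilings that prevent the prism from having a simple description. We have no polynomial partition on which to recurse, so we use the theorem itself, one dimension lower. The ingredient that makes this affordable is Lemma~\ref{guards}, which reduces the number of relevant pairs from quadratic to linear.

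\subsection{Incidences and Zarankiewicz's problem}

For finite sets $P$ of points and $A$ of parameters, let $I(P,A)$ be the number of pairs $(p,a)\in P\times A$ with $p\in E_a$. We call $(P,A)$ \emph{$K_{u,v}$-free} if no $u$ points of $P$ lie in $E_a$ for $v$ different parameters $a\in A$.

\begin{theorem}[Incidences with definable sets]\label{incidences}
Let $E\subset M^d\times M^e$ be definable, let $d,e,u,v\geq2$, and put $s=\min(e,u)$. If $P\subset M^d$ has $m$ elements, $A\subset M^e$ has $n$ elements, and $(P,A)$ is $K_{u,v}$-free, then for every $\eps>0$,
\[
I(P,A)=O_{u,v}\Big(m^{\frac{s(d-1)}{ds-1}+\eps}\,n^{\frac{d(s-1)}{ds-1}}+m+n\Big).
\]
\end{theorem}

For semi-algebraic $E$ and $s=e$, this is the theorem of Fox et al.~\cite{FPSSZ}. For definable $E$, the earlier bound~\cite{CGS,And} has $2d-2$ in place of $d$, and no $\eps$. For example, if $d=e=3$, $u\ge 3$ and $m=n$, then the bound improves from $O(n^{17/11})$ to $O(n^{3/2+\eps})$.

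The theorem also says something about algebraic hypersurfaces that bounds in terms of the degree do not.

\begin{corollary}[Sparse polynomials]\label{sparse}
Let $d,s,v\ge2$. Consider $m$ points and $n$ hypersurfaces in $\RR^d$, where each hypersurface is the zero set of a polynomial with at most $\ell$ monomials. If no $s$ of the points lie on $v$ of the hypersurfaces, then the number of incidences satisfies the bound in Theorem~\ref{incidences}. The constant depends on $d,s,v,\ell,\eps$, but not on the degrees.
\end{corollary}

\subsection{Regularity of definable hypergraphs}

Chernikov and Starchenko~\cite{CS} showed that definable hypergraphs have almost homogeneous partitions with a number of parts that is polynomial in the reciprocal of the error. In the semi-algebraic case, Tidor and Yu~\cite{TY} used multilevel polynomial partitioning to show that the exponent can be taken to be the dimension. We extend this, up to $\eps$, to o-minimal structures.

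\begin{theorem}[Regularity]\label{regularity}
Let $E\subset M^{d_1}\times\dots\times M^{d_q}$ be definable, where each $d_i\ge1$. Let $P_i\subset M^{d_i}$ be finite nonempty sets, let $\eps>0$, and let $0<\delta<1$. Then each $P_i$ can be partitioned into $O(\delta^{-d_i-\eps})$ parts, so that at most $\delta|P_1|\cdots|P_q|$ tuples lie in products of parts that are crossed by $E$.
\end{theorem}

\section{Partitioning with respect to definable sets}

This section contains the proofs of Theorems~\ref{partition} and~\ref{cutting}. Both are deduced from a statement about a single cell.

\subsection{Some o-minimal geometry}

We rely on three known results. By a \emph{measure} we always mean a probability measure with finite support.

\begin{theorem}[Uniform finiteness; see {\cite[Chapter 3]{vdD}}]\label{finite}
For every definable family of subsets of $M$ there is a constant $C$ such that each member is a union of at most $C$ points and intervals.
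\end{theorem}

\begin{theorem}[Membership patterns; see~\cite{ADHMS,Basu}]\label{patterns}
Given $n\ge1$ members of a definable family in $M^d$, call two points equivalent if they belong to the same members. Then there are $O(n^d)$ equivalence classes.
\end{theorem}

The \emph{dual} of the family $\{E_a\}$ consists of the sets $E^x=\{a\in M^s\mid x\in E_a\}$. By Theorem~\ref{patterns} for the dual family, the sets $E_a$ cut out $O(n^s)$ subsets of any $n$ points. Hence definable families have finite VC-dimension, and the $\eps$-net theorem takes the following form.

\begin{theorem}[Haussler and Welzl~\cite{HW}]\label{nets}
Fix a definable family. For every measure $\mu$ and every $0<\eta\le1/2$, the support of $\mu$ has a nonempty subset of size $O(\eta^{-1}\log\eta^{-1})$, called an \emph{$\eta$-net}, that meets every member of measure at least $\eta$.
\end{theorem}

We will need our cells to be described by boundedly many of the given parameters.

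\begin{definition}
A \emph{template} is a finite list $\Psi$ of definable subsets of $M^d\times(M^s)^b$, for some $b$. For $A\subset M^s$, we write $\Psi(A)$ for the collection of all sets
\[
\{x\in M^d\mid (x,a_1,\dots,a_b)\in D\},\qquad D\in\Psi,\quad a_1,\dots,a_b\in A.
\]
\end{definition}

Thus $|\Psi(A)|=O(|A|^b)$. Finitely many definable families can be merged into one, by adding a coordinate that holds a \emph{tag} from a fixed finite subset of $M$. In particular, $\Psi(M^s)$ is contained in a definable family.

We will often pass to auxiliary families whose parameters are tuples, of fixed length, made of elements of $A$ and of tags. A template for such a family yields a template for the original parameters, by substituting the tags in all possible ways. We make these substitutions without comment.

\subsection{Heavy cells}

\begin{proposition}[Finding a heavy cell]\label{heavy}
For every definable family $\{E_a\}$ in $M^d$ there is a template $\Psi$, and for every $\eps>0$ a constant $c>0$, with the following property. For every set $A$ of $n\geq1$ parameters and every measure $\mu$ on $M^d$, some $\Delta\in\Psi(A)$ satisfies $\mu(\Delta)\ge c\,n^{-d-\eps}$ and is crossed by no $E_a$ with $a\in A$.
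\end{proposition}

The proof is by induction on $d$, and it uses the induction hypothesis in the following weighted form.

\begin{lemma}\label{weighted}
Suppose that Proposition~\ref{heavy} holds for a family $\{E_a\}$ in $M^d$, with template $\Psi$. Then for every $\eps>0$ there is a constant $0<c\le 1/2$ with the following property. For every measure $\mu$ on $M^d$, every measure $\nu$ on a set $A$ of parameters, and every $r\ge2$, some $\Delta\in\Psi(A)$ satisfies
\[
\mu(\Delta)\ge c\,r^{-d-\eps}\qquad\text{and}\qquad \nu\{a\mid E_a\text{ crosses }\Delta\}<1/r.
\]
\end{lemma}
\begin{proof}
The sets $\{a\mid E_a\text{ crosses }\Delta\}$, for $\Delta\in\Psi(M^s)$, belong to one definable family. Let $R\subset A$ be a $(1/r)$-net for this family with respect to $\nu$, so that $|R|=O(r\log r)$. Apply Proposition~\ref{heavy} to $R$, with $\eps/2$.
\end{proof}

\subsection{Lifting cells to prisms}\label{prisms}

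Let $\{E_a\}$ be a definable family in $M^{d+1}$, and write points as $(y,z)\in M^d\times M$. As in~\cite[Appendix A]{SZ}, we keep count of what happens on the ray below a point. Let $h_a(y,z)$ be the largest $i$ for which there are $z_0<\dots<z_i\le z$ such that the points $(y,z_0),\dots,(y,z_i)$ alternate between $E_a$ and its complement. By Theorem~\ref{finite}, we have $0\le h_a\le K$ for some constant $K$.

The function $h_a(y,\cdot)$ is nondecreasing. Moreover,
\begin{equation}\label{level}
h_a(y,z)=h_a(y,z')\quad\Longrightarrow\quad\big((y,z)\in E_a\iff(y,z')\in E_a\big).
\end{equation}
Indeed, suppose that $z<z'$. The last point of a longest alternating sequence for $z$ is on the same side of $E_a$ as $(y,z)$. If $(y,z')$ is on the other side, then it extends this sequence.

A \emph{label} is a pair $g=(a,i)$ with $0\le i\le K+1$, where $i$ is encoded by a tag. Let $G(A)$ be the set of labels with $a\in A$. For $g=(a,i)$, put
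\[
I_g(y)=\{z\mid h_a(y,z)<i\}.
\]
These sets are initial segments of $M$, so they are linearly ordered by inclusion. The values $i=0$ and $i=K+1$ give $\emptyset$ and $M$.

For labels $f$ and $g$, which we regard as a floor and a ceiling, define
\[
J_{f,g}(y)=\begin{cases}I_g(y)&\text{if }I_g(y)\supsetneq I_f(y),\\ M&\text{otherwise.}\end{cases}
\]
The corresponding \emph{prism} over a set $\Delta\subset M^d$ is
\[
\Pi(\Delta,f,g)=\{(y,z)\mid y\in\Delta,\ z\in J_{f,g}(y)\setminus I_f(y)\}.
\]
Finally, let $F_{f,a}$ be the set of those $y\in M^d$ for which $E_a$ contains the points just above the floor. Precisely, $y\in F_{f,a}$ if there is a $z\notin I_f(y)$ such that $(y,z')\in E_a$ for all $z'\le z$ with $z'\notin I_f(y)$. All these objects depend definably on their parameters.

\begin{lemma}\label{prism}
Let $f,g\in G(A)$ and $\Delta\subset M^d$. Suppose that
\begin{enumerate}
\item[(i)] $J_{f,g}(y)\subset J_{f,g'}(y)$ for all $y\in\Delta$ and $g'\in G(A)$, and
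\item[(ii)] no $F_{f,a}$ with $a\in A$ crosses $\Delta$.
\end{enumerate}
Then no $E_a$ with $a\in A$ crosses $\Pi(\Delta,f,g)$.
\end{lemma}
\begin{proof}
Let $y\in\Delta$, and suppose that $S=J_{f,g}(y)\setminus I_f(y)$ is nonempty. For $g'\in G(A)$, the set $I_{g'}(y)$ is either contained in $I_f(y)$ or equal to $J_{f,g'}(y)$. In the first case it misses $S$, and in the second it contains $S$, by (i). Hence, for each $a\in A$, the function $h_a(y,\cdot)$ is constant on $S$.

By~\eqref{level}, $\{y\}\times S$ is contained in $E_a$ or is disjoint from it. Since $S$ is a nonempty initial segment of $M\setminus I_f(y)$, the first alternative holds exactly when $y\in F_{f,a}$. By (ii), this condition does not depend on $y\in\Delta$.
\end{proof}

A first consequence is the familiar cylindrical decomposition (compare~\cite{Basu}). It is wasteful, but we will apply it only to logarithmically many sets.

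\begin{lemma}\label{crude}
For every definable family in $M^d$ there is a definable family $\D$ such that, given $n\ge2$ members of the first family, $M^d$ can be partitioned into $n^{O(1)}$ members of $\D$ that none of them crosses.
\end{lemma}
\begin{proof}
The space $M^0$ is a single point, so the case $d=0$ is trivial. To pass from $d$ to $d+1$, let $A$ be the set of parameters. Partition $M^d$ with respect to the $O(n^2)$ sets $F_{f,a}$ and $\{y\mid I_f(y)\subset I_g(y)\}$, where $a\in A$ and $f,g\in G(A)$.

Over a resulting cell $\Delta$, the inclusions among the sets $I_g(y)$ do not depend on $y$. Choose labels $g_0,\dots,g_j$ representing the distinct ones, in increasing order. The $O(n)$ prisms $\Pi(\Delta,g_{i-1},g_i)$ partition $\Delta\times M$, and Lemma~\ref{prism} applies to each of them.
\end{proof}

\subsection{Depth cycles and ceilings}

A \emph{depth order} over $M^d$ is a definable relation $a\prec_y b$, for $y\in M^d$ and $a,b\in M^s$, that is a strict linear order on $M^s$ for each $y$. The \emph{lowest} element of a finite set $A$ at $y$ is its minimum under $\prec_y$. We say that $a$ and $b$ form a \emph{depth cycle} (of length two) over $U\subset M^d$ if $a\prec_y b$ and $b\prec_{y'}a$ for some $y,y'\in U$. Equivalently, $U$ is crossed by
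\[
L_{a,b}=\{y\mid a\prec_y b\}.
\]

The lowest element of $A$ can vary over $U$ only if some pair forms a depth cycle over $U$. We could remove all such cycles by applying Proposition~\ref{heavy} to the $n^2$ sets $L_{a,b}$, but this would guarantee a cell of measure only about $n^{-2d}$. The next lemma fixes the lowest element at half this cost in the exponent.

\begin{lemma}\label{key}
Suppose that Proposition~\ref{heavy} holds in dimension $d$. Let $\prec$ be a depth order over $M^d$, and let $\{F_a\}$ be a definable family in $M^d$ with the same parameter space. Then there is a template $\Psi$, and for every $\eps>0$ a constant $c>0$, with the following property. For every set $A$ of $n\ge1$ parameters and every measure $\mu$ on $M^d$, there is a set $\Delta\in\Psi(A)$ such that $\mu(\Delta)\ge c\,n^{-d-\eps}$, no $F_a$ with $a\in A$ crosses $\Delta$, and the same element of $A$ is lowest at all points of $\Delta$.
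\end{lemma}

The lemma is proved in Appendix~\ref{app}. We first show how it closes the induction.

\begin{proof}[Proof of Proposition~\ref{heavy} using Lemma~\ref{key}]
The case $d=0$ is trivial. Assume the proposition in dimension $d$, and let $\{E_a\}$, $A$ and $\mu$ be given in dimension $d+1$. We use the notation of Section~\ref{prisms}.

First we choose the floor. To each point $(y,z)$ in the support of $\mu$, assign a label $f\in G(A)$ for which $I_f(y)$ is largest subject to $z\notin I_f(y)$. There are $(K+2)n$ labels, so one label $f$ is assigned to a set $X$ of points with
\[
\mu(X)\geq\frac{1}{(K+2)n}.
\]
By the maximality of $I_f(y)$,
\begin{equation}\label{inside}
z\in J_{f,g}(y)\setminus I_f(y)\qquad\text{for all }(y,z)\in X\text{ and }g\in G(A).
\end{equation}
Let $\mu'$ be the projection to $M^d$ of $\mu$ conditioned on $X$.

Next we choose the ceiling. Over each $y$, order all pairs of labels $(f',g)$ by inclusion of the initial segments $J_{f',g}(y)$, and break ties lexicographically. This is a depth order.\footnote{A parameter that does not encode a pair of labels is given the segment $M$ and the empty attached set.} Attach the set $F_{f',a}$ to the pair $(f',(a,i))$. Apply Lemma~\ref{key} to the $(K+2)n$ pairs $(f,g)$, $g\in G(A)$, and to the measure $\mu'$. We get a set $\Delta$ with $\mu'(\Delta)=\Omega(n^{-d-\eps})$ and a label $g$ that satisfy both hypotheses of Lemma~\ref{prism}.

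Thus no $E_a$ with $a\in A$ crosses $\Pi(\Delta,f,g)$. By~\eqref{inside}, this prism contains every point of $X$ that lies over $\Delta$. Its measure is therefore at least
\[
\mu(X)\,\mu'(\Delta)=\Omega\big(n^{-(d+1)-\eps}\big).
\]
The prism is defined from $\Delta$, $f$ and $g$ by a fixed formula. Hence it belongs to $\Psi(A)$ for a template $\Psi$ that depends only on the family $\{E_a\}$.
\end{proof}

\subsection{From one cell to many}

\begin{proof}[Proof of Theorem~\ref{cutting} using Proposition~\ref{heavy}]
We first cover the space, and then make the cells disjoint. Let $\Psi$ be the template from Proposition~\ref{heavy}, and put $\delta=\eps/4$. We may assume that $A$ is nonempty.

Let $R$ be a finite nonempty set of parameters. Choose one point from each equivalence class determined by $\Psi(R)$. By Theorem~\ref{patterns}, the number of points is polynomial in $|R|$. Repeatedly apply Proposition~\ref{heavy} to $R$ and to the uniform measure on the chosen points that are not yet covered. Each new cell covers a fraction $\Omega(|R|^{-d-\delta/2})$ of these points, so $O(|R|^{d+\delta/2}\log(2|R|))$ cells cover them all. These cells are unions of equivalence classes, so they cover $M^d$.

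Now take $R$ to be a $(1/\rho)$-net, as in the proof of Lemma~\ref{weighted}. We find that, for every finite nonempty set $B$ of parameters and every $\rho\ge2$, the space $M^d$ is covered by $O(\rho^{d+\delta})$ members of $\Psi(B)$, each crossed by $E_a$ for fewer than $|B|/\rho$ parameters $a\in B$. Fix a constant $\rho$ so large that the size of this cover is at most $\rho^{d+2\delta}$.

We build a tree in which each node has a region $W$ and a list $B\subset A$, containing every $a\in A$ for which $E_a$ crosses $W$. The root is $(M^d,A)$, and a node with an empty list is a leaf. At any other node, take the above cover $U_1,U_2,\dots$ for $B$. The $i$-th child has the region
\[
(W\cap U_i)\setminus(U_1\cup\dots\cup U_{i-1}),
\]
and its list consists of those $a\in B$ for which $E_a$ crosses $U_i$. The depth of the tree is at most $\log_\rho n+1$, so there are $O(n^{d+2\delta})$ leaves. Their regions partition $M^d$, and no $E_a$ with $a\in A$ crosses any of them.

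The region of a leaf is a Boolean combination of $O(\log(2n))$ members of $\Psi(M^s)$. Apply Lemma~\ref{crude} to these members, and keep the cells that lie in the region. Doing so for all leaves partitions $M^d$ into $O(n^{d+3\delta})$ uncrossed cells. They come from a definable family $\D$ that depends only on $\Psi$.

Finally, the sets $\{a\mid E_a\text{ crosses }\Delta\}$, $\Delta\in\D$, form a definable family. Take a $(1/r)$-net for this family with respect to the uniform measure on $A$, and run the construction with this net in place of $A$. We obtain $O((r\log r)^{d+3\delta})=O(r^{d+\eps})$ cells, each crossed at most $n/r$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{partition} using Theorem~\ref{cutting}]
We follow Matou\v{s}ek's method of test sets and iterative reweighting~\cite{Mat}. Apply Theorem~\ref{cutting} in the parameter space $M^s$ to the dual sets $E^p$, $p\in P$, with $r=t+1$ and $\eps=1$. This gives $O(t^{s+1})$ nonempty cells, each crossed by $E^p$ for at most $m/(t+1)<k$ points $p\in P$. For each cell $\sigma$, define
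\[
T^+_\sigma=\bigcup_{a\in\sigma}E_a,\qquad T^-_\sigma=\bigcap_{a\in\sigma}E_a.
\]
Let $\T$ be the collection of these \emph{test sets}. They belong to a definable family that depends only on $E$. A point $p$ lies in $T^+_\sigma\setminus T^-_\sigma$ exactly when $E^p$ crosses $\sigma$, so this difference contains fewer than $k$ points of $P$.

Suppose that $\Delta$ contains at least $k$ points of $P$ and is crossed by $E_a$, where $a\in\sigma$. Then $\Delta$ meets $T^+_\sigma$ and is not contained in $T^-_\sigma$. If neither of these sets crossed $\Delta$, we would have $\Delta\subset T^+_\sigma\setminus T^-_\sigma$, which is impossible. It is therefore enough to bound the number of sets $\Delta_i$ crossed by a test set.

Give each test set weight $1$. We choose $P_j$ and $\Delta_j$ for $j=t,t-1,\dots,1$. At step $j$, the set $Q$ of unused points satisfies $jk\le|Q|<(j+1)k$. Let $c$ be the constant of Lemma~\ref{weighted} for the family of test sets, and put $r_j=(cj)^{1/(d+\eps)}$.

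If $r_j\geq2$, apply that lemma with $r=r_j$ to the uniform measure on $Q$ and to the normalized weights. It gives a set $\Delta_j$ that contains at least $|Q|/j\geq k$ points of $Q$. If $r_j<2$, put $\Delta_j=M^d$. In both cases, the test sets that cross $\Delta_j$ carry at most a fraction $2/r_j$ of the total weight. Double their weights, and let $P_j$ consist of $k$ points of $Q\cap\Delta_j$. At the last step $\Delta_1=M^d$, and we take $P_1=Q$ instead.

A test set that crosses $\kappa$ of the sets $\Delta_j$ has final weight $2^\kappa$. Hence
\[
2^\kappa\le|\T|\prod_{j=1}^t(1+2/r_j),
\]
and so
\[
\kappa=O\Big(\log(2t)+\sum_{j=1}^t j^{-1/(d+\eps)}\Big)=O\big(t^{1-1/(d+\eps)}\big)=O\big(t^{1-1/d+\eps}\big).
\]
The family $\D$ consists of $M^d$ and the sets given by the template for the test sets.
\end{proof}

\section{Incidences}

We prove Theorem~\ref{incidences} by the scheme used in~\cite{FPSSZ} and in~\cite[Section 3]{SZ}: a weak bound is applied separately to the pieces of a partition. Theorem~\ref{partition} allows any number of pieces, so one round suffices. In this section, constants may also depend on $u$ and $v$.

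\subsection{Two weaker bounds}

We use the following result of Fox et al.~\cite[Theorem 2.1]{FPSSZ}. Consider a $K_{w,w}$-free bipartite graph with sides of sizes $m$ and $n$. If, for every $z\ge1$, the neighborhoods of the vertices of the second side cut out at most $Cz^\ell$ subsets of any $z$ vertices of the first side, then the graph has $O_{C,\ell,w}(mn^{1-1/\ell}+n)$ edges.

\begin{lemma}
Under the hypotheses of Theorem~\ref{incidences},
\begin{align}
I(P,A)&=O(mn^{1-1/s}+n),\label{weak1}\\
I(P,A)&=O(nm^{1-1/d}+m).\label{weak2}
\end{align}
\end{lemma}
\begin{proof}
By Theorem~\ref{patterns}, the quoted result applies with $w=\max(u,v)$ and $\ell=e$. After exchanging the sides, it applies with $\ell=d$. This proves~\eqref{weak2}, and also~\eqref{weak1} when $s=e$. When $s=u$, \eqref{weak1} is the K\H{o}v\'ari--S\'os--Tur\'an bound~\cite{KST} for $K_{u,v}$-free graphs.
\end{proof}

\subsection{Proof of Theorem \ref{incidences}}

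Assume that $m,n\ge1$, and put
\[
\tau=m^{\frac{ds}{ds-1}}\,n^{-\frac{d}{ds-1}}.
\]
If $\tau<1$, then $m<n^{1/s}$, and~\eqref{weak1} gives $I(P,A)=O(n)$. If $\tau>m/u$, then $n=O(m^{1/d})$, and~\eqref{weak2} gives $I(P,A)=O(m)$.

In the remaining case, apply Theorem~\ref{partition} with $k=\lceil m/\tau\rceil$. Then $u\le k\le m$ and $\tau/4\le t\le\tau$. Each part has at least $u$ points, so it is contained in $E_a$ for fewer than $v$ parameters $a\in A$. Such containments account for at most $vm$ incidences.

Let $n_i$ be the number of $a\in A$ for which $E_a$ crosses $P_i$. Then $\sum_i n_i=O(nt^{1-1/d+\eps})$, and $|P_i|\le2m/t$. By~\eqref{weak1} and H\"older's inequality, the number of remaining incidences is
\[
O\Big(\frac mt\sum_i n_i^{1-1/s}+\sum_i n_i\Big)
=O\Big(t^\eps\Big(mn^{1-1/s}\,t^{-\frac{s-1}{ds}}+nt^{1-1/d}\Big)\Big).
\]
For $t=\tau$, both terms in the inner parentheses equal $m^{\frac{s(d-1)}{ds-1}}n^{\frac{d(s-1)}{ds-1}}$. Since $t^\eps\le m^\eps$, the theorem follows. \qed

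\begin{proof}[Proof of Corollary~\ref{sparse}]
We work in the real exponential field, which is o-minimal~\cite{Wil}. For $x\ne0$, we have $x^\alpha=\pm\exp(\alpha\log|x|)$, where the sign depends on the sign of $x$ and the parity of $\alpha$. Treat the coefficients, the exponents and their parities as separate real parameters. Then all zero sets of polynomials with at most $\ell$ monomials belong to one definable family. Add unused parameters so that $e\geq s$, and apply Theorem~\ref{incidences} with $u=s$.
\end{proof}

\section{Regularity of definable hypergraphs}

\begin{proof}[Proof of Theorem~\ref{regularity}]
We define families $\D_q,\dots,\D_1$, in this order. Suppose that $\D_j$ is known for $j>i$. Given points $x_j\in M^{d_j}$ for $j<i$ and sets $\Delta_j\in\D_j$ for $j>i$, consider
\begin{equation}\label{sections}
\big\{x\in M^{d_i}\ \big|\ \{(x_1,\dots,x_{i-1},x)\}\times\Delta_{i+1}\times\dots\times\Delta_q\subset E'\big\},
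\end{equation}
where $E'$ is $E$ or its complement. These sets form a definable family. Let $\D_i$ be the family that Theorem~\ref{partition} associates with it, together with all singletons.

Apply Theorem~\ref{partition} to $P_i$, with its $\eps$ chosen so that the exponent is $1-1/(d_i+\eps)$. If there are $t$ parts, then for each set~\eqref{sections}, only a fraction $O(t^{-1/(d_i+\eps)})$ of the points of $P_i$ belong to parts whose enclosing cells it crosses. This fraction is at most $\delta/(2q)$ once $t\geq t_i$, for some integer $t_i=O(\delta^{-d_i-\eps})$. If $|P_i|\geq t_i$, we take $k=\lfloor|P_i|/t_i\rfloor$, which gives $t_i\le t\le2t_i$. Otherwise we use singletons as parts and as cells, and these are never crossed.

Let $(p_1,\dots,p_q)$ lie in a product of parts that is crossed by $E$, and let $\Delta_j$ be the cell of the part containing $p_j$. For $0\le i\le q$, put
\[
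B_i=\{(p_1,\dots,p_i)\}\times\Delta_{i+1}\times\dots\times\Delta_q.
\]
Then $E$ crosses $B_0$ but not the single point $B_q$. So for some $i$ it crosses $B_{i-1}$ but not $B_i$. For this $i$, one of the two sets~\eqref{sections} with $x_j=p_j$ contains $p_i$ but not all of $\Delta_i$, and therefore crosses $\Delta_i$.

These two sets are determined by the points $p_j$ with $j\ne i$. Once those points are fixed, at most a fraction $\delta/q$ of the choices of $p_i$ lead to such a crossing. Summing over $i$ completes the proof.
\end{proof}

\subsection{Discussion}

Our results do not reproduce every feature of polynomial partitioning, and we mention two gaps.

\medskip
\noindent{\bf (a)} The proof does not remove $\eps$, and the constants grow very quickly as $\eps$ decreases. The main cause is the doubly exponential bound in Lemma~\ref{guards}.

\medskip
\noindent{\bf (b)} In a polynomial partition, a variety of high codimension meets fewer cells than a hypersurface does~\cite{Gut}. Theorem~\ref{partition} makes no such distinction. This is the property that Sharir and Zahl need for space curves, so we do not obtain their bound on pseudo-segments for definable curves.

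\appendix
\section{Cutting depth cycles: Proof of Lemma \ref{key}}\label{app}

Fix a depth order over $M^d$, and recall that $L_{a,b}=\{y\mid a\prec_y b\}$. We begin by showing that nearly every element has two others which, between them, pass below it almost everywhere. It is essential that the number two does not grow as the error $\eta$ decreases.

\begin{lemma}[Two guards suffice]\label{guards}
For every $0<\eta\le1/2$ there is a constant $\gamma\geq1$ with the following property. For every measure $\mu$ on $M^d$ and every finite set $A$ of parameters, all but at most $\gamma$ elements $a\in A$ have \emph{guards} $a',a''\in A\setminus\{a\}$ such that
\[
\mu(L_{a,a'}\cap L_{a,a''})<\eta.
\]
\end{lemma}
\begin{proof}
The sets $L_{a,a'}\cap L_{a,a''}$ form a definable family. Let $y_1,\dots,y_N$ be an $\eta$-net for this family with respect to $\mu$. By repeating points, we may assume that $N$ depends only on $\eta$ and on the depth order. Put $\gamma=2^{2^{N-1}}$.

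Suppose that more than $\gamma$ elements of $A$ have no guards, and list them in the order $\prec_{y_1}$. The Erd\H{o}s--Szekeres theorem~\cite{ES} says that a sequence of more than $k^2$ distinct elements of a linear order has a monotone subsequence of more than $k$ elements. Apply it successively to $\prec_{y_2},\dots,\prec_{y_N}$ (this iteration goes back to de Bruijn). We are left with three elements $a',a,a''$, none of which has guards, such that $a$ lies between the other two in each of the $N$ orders.

No point of the net belongs to $L_{a,a'}\cap L_{a,a''}$, so this set has measure less than $\eta$. Hence $a'$ and $a''$ are guards of $a$, a contradiction.
\end{proof}

We now return to the statement from Section 2.

\begin{keyagain}
Suppose that Proposition~\ref{heavy} holds in dimension $d$. Let $\prec$ be a depth order over $M^d$, and let $\{F_a\}$ be a definable family in $M^d$ with the same parameter space. Then there is a template $\Psi$, and for every $\eps>0$ a constant $c>0$, with the following property. For every set $A$ of $n\ge1$ parameters and every measure $\mu$ on $M^d$, there is a set $\Delta\in\Psi(A)$ such that $\mu(\Delta)\ge c\,n^{-d-\eps}$, no $F_a$ with $a\in A$ crosses $\Delta$, and the same element of $A$ is lowest at all points of $\Delta$.
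\end{keyagain}

\begin{proof}
Put $\delta=\eps/3$. Merge the sets $F_a$ and $L_{a,b}$ into one definable family. Let $\Psi_0$ be its template from Proposition~\ref{heavy}, and let $c_0$ be the constant from Lemma~\ref{weighted}, with $\delta$ in place of $\eps$. Fix a constant $r\ge8$ so large that
\begin{equation}\label{eta}
\eta:=c_0r^{-d-\delta}\ \ge\ (r/4)^{-d-2\delta}.
\end{equation}
Then let $\gamma$ be given by Lemma~\ref{guards} for this $\eta$. Note that $\Psi_0$ does not depend on $\eps$, and that $c_0$ does not depend on $r$.

For $B\subset A$ and $U\subset M^d$, call an element $a\in B$ \emph{active} for $(B,U)$ if $F_a$ crosses $U$, or if $a$ is the lowest element of $B$ at some point of $U$.

\paragraph{One step of the recursion.}
Let $B\subset A$ with $|B|>\gamma r$, and let $\lambda$ be any measure on $M^d$. We claim that there is a set $U\in\Psi_0(A)$ with $\lambda(U)\geq\eta$ such that at most $4|B|/r$ elements are active for $(B,U)$.

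Apply Lemma~\ref{guards} to $B$ and $\lambda$, and fix guards $a',a''$ for each $a\in B$ that has them. Form a list of at most $3|B|$ sets, by entering $F_a$ for each $a\in B$, and $L_{a,a'}$ and $L_{a,a''}$ for each guarded $a$. Apply Lemma~\ref{weighted} to $\lambda$ and to the uniform measure on this list. We get a set $U\in\Psi_0(A)$ with $\lambda(U)\geq\eta$ that is crossed by at most $3|B|/r$ entries.

Suppose that a guarded element $a$ is the lowest element of $B$ at some $y\in U$. Then $a$ is below both of its guards at $y$. On the other hand,
\[
\lambda(U)\geq\eta>\lambda(L_{a,a'}\cap L_{a,a''}),
\]
so at some other point of $U$ one of the guards is below $a$. Thus $a$ forms a depth cycle over $U$ with this guard, and $L_{a,a'}$ or $L_{a,a''}$ crosses $U$.

Consequently, every active guarded element has one of its own entries crossing $U$. The number of active elements is at most $3|B|/r+\gamma\le4|B|/r$, as claimed.

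\paragraph{Iterating.}
Start with $A_0=A$ and $W_0=M^d$. As long as $|A_i|>\gamma r$, apply the claim to $B=A_i$ and to $\mu$ conditioned on $W_i$, and call the resulting set $U_{i+1}$. Put $W_{i+1}=W_i\cap U_{i+1}$, and let $A_{i+1}$ be the set of elements that are active for $(A_i,U_{i+1})$. We have
\begin{equation}\label{invariant}
\text{every element that is active for $(A,W_i)$ belongs to $A_i$.}
\end{equation}
This is clear for $i=0$. An element that is active for $(A,W_{i+1})$ is active for $(A,W_i)$, so it belongs to $A_i$ by induction. Since $W_{i+1}\subset U_{i+1}$ and $A_i\subset A$, it is then active for $(A_i,U_{i+1})$. This proves~\eqref{invariant}.

Suppose that the process stops after $j$ steps. Then $|A_j|\le\gamma r$ and $1\le|A_j|\le n(4/r)^j$. Hence $(r/4)^j\le n$, and in particular $j\le\log_2n$. By~\eqref{eta},
\[
\mu(W_j)\geq\eta^j\geq n^{-d-2\delta}.
\]

\paragraph{Recovering a simple cell.}
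The description of $W_j$ may have logarithmic length. To shorten it, consider the sets
\[
U_1,\dots,U_j,\qquad F_a\quad(a\in A_j),\qquad L_{a,b}\quad(a,b\in A_j).
\]
There are $O(\log(2n))$ of them, and they belong to one definable family that does not depend on $\eps$. Apply Proposition~\ref{heavy} in dimension $d$, with $1$ in place of $\eps$, to these sets and to $\mu$ conditioned on $W_j$. We obtain a set $\Delta\in\Psi(A)$, for a template $\Psi$ that does not depend on $\eps$, which is crossed by none of them and satisfies
\[
\mu(\Delta\cap W_j)=\Omega\big(n^{-d-2\delta}\log^{-d-1}(2n)\big)=\Omega\big(n^{-d-\eps}\big).
\]

Since $\Delta$ meets $W_j$ and no $U_i$ crosses it, we have $\Delta\subset W_j$. No $F_a$ with $a\in A$ crosses $\Delta$: this holds by construction if $a\in A_j$, and by~\eqref{invariant} otherwise. Again by~\eqref{invariant}, the lowest element of $A$ at any point of $\Delta$ belongs to $A_j$. No two elements of $A_j$ form a depth cycle over $\Delta$, so this lowest element is the same throughout $\Delta$.
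\end{proof}

\end{document}
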